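\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\End}{\operatorname{End}_d^k}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Periodic subvarieties for general endomorphisms]{Periodic subvarieties for general\\ endomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

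\begin{abstract}
Let $k,d\geq2$. We show that the endomorphisms of $\P^k$ of degree $d$ having neither a periodic subvariety of dimension between $1$ and $k-1$ nor a finite totally invariant set form a nonempty Zariski open set. This proves, in every dimension, the conjecture of DeMarco and Mavraki that a general endomorphism has no special subvarieties of positive dimension, and removes its restriction on their degree. We also show that under these maps the degree of every proper subvariety grows at the maximal exponential rate, and we determine the periodic subvarieties of $(f,\ldots,f)$ in $(\P^k)^m$ for general $f$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an endomorphism of the complex projective space $\P^k$, $k\geq2$, given by forms of degree $d\geq2$, and let $\End$ denote the variety of all such maps. An irreducible subvariety $Z\subset\P^k$ is \emph{periodic} if $f^n(Z)=Z$ for some $n\geq1$. The smallest such $n$ is its \emph{period}. Periodic points are always Zariski dense, and our concern is with \emph{intermediate} subvarieties, those with $0<\dim Z<k$.

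For split maps of $(\P^1)^m$, periodic subvarieties were described by Medvedev and Scanlon \cite{MS} in the polynomial case and by Pakovich \cite{PakInv} in the rational case. Pakovich proved that, for a fixed pair of non-special rational functions, the periods of curves with dominant projections are bounded \cite{PakBounds}, and that for pairs in a Zariski open set all these periods are equal to one \cite{PakGen}. These results rest on the theory of decompositions of rational functions in one variable.

Much less is known for endomorphisms of $\P^k$. Fakhruddin \cite{F14} proved that a map with algebraically independent coefficients has no intermediate periodic subvariety. His theorem says nothing about maps defined over number fields. Each choice of degree and period gives a closed locus in $\End$, and the question is whether the union of these countably many loci is Zariski dense. For example, a postcritically finite map has a periodic hypersurface. That these maps are not Zariski dense was conjectured by Ingram, Ramadas and Silverman \cite{IRS}, and proved by Gauthier, Taflin and Vigny \cite{GTV} using bifurcation theory and arithmetic equidistribution.

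The question also arises in the dynamical Manin--Mumford problem. There a proper subvariety $Z$ is called \emph{$f$-special} if it is contained in a subvariety $Y$ with $f^n(Y)=Y$ and is preperiodic under a polarized endomorphism of $Y$ commuting with $f^n$. This includes all $f$-preperiodic subvarieties. DeMarco and Mavraki conjectured that, for every $D$, the maps with a positive-dimensional special subvariety of degree at most $D$ lie in a proper closed subset $V_D\subset\End$ (see \cite[Section~1]{GT}). Gauthier and Taflin \cite{GT} recently proved this for $k=2$. In higher dimension they showed that, for $f$ in an open set depending on $D$, such subvarieties lie in a hypersurface. Periodic curves of regular polynomial endomorphisms of the plane were studied by Xie \cite{Xie} and Zhong \cite{Zhong}.

In this paper we show that finitely many of the above loci already account for all of them, apart from maps with a finite totally invariant set. Recall that a set $S$ is \emph{totally invariant} if $f^{-1}(S)=S$. We call $f$ \emph{minimal} if it has no intermediate periodic subvariety and no nonempty finite totally invariant set.

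\begin{theorem}\label{thm:main}
For all $k,d\geq2$, the minimal maps form a nonempty Zariski open subset of $\End$, defined over $\Q$. Moreover, there is an integer $N_0=N_0(k,d)$ such that every non-minimal $f\in\End$ has either an intermediate periodic subvariety whose period and degree are at most $N_0$, or a nonempty totally invariant set of at most $N_0$ points.
\end{theorem}

In particular, for every $f$ in this open set, \emph{every} infinite orbit is Zariski dense. Since a minimal map is not postcritically finite, we also obtain an algebraic route to the non-density theorem of \cite{GTV}.

The degree of $f^n(Z)$ is at most $d^{\,n\dim Z}\deg Z$, and it stays bounded when $Z$ is periodic. For minimal maps no intermediate exponential rate occurs.

\begin{theorem}\label{thm:growth}
Let $f\in\End$ be minimal, and let $Z\subset\P^k$ be an intermediate subvariety. Then $f$ maps $f^j(Z)$ birationally onto its image for all $j$ outside a set of density zero. Consequently,
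\[
 \lim_{n\to\infty}\bigl(\deg f^n(Z)\bigr)^{1/n}=d^{\,\dim Z}.
\]
\end{theorem}

Together, these theorems give the conjecture of DeMarco and Mavraki for all $k$, with a set $V_D$ that does not depend on $D$.

\begin{corollary}\label{cor:DM}
A minimal map $f\in\End$ has no $f$-special subvariety of positive dimension.
\end{corollary}

Combining Theorem~\ref{thm:main} with a theorem of Zhang \cite{Zhang} on centralizers, we also extend the description in \cite{PakGen} of periodic curves of a general diagonal map from $\P^1$ to $\P^k$.

\begin{theorem}\label{thm:product}
There is a nonempty Zariski open subset of $\End$ such that, for $f$ in this subset and every $m\geq1$, each periodic subvariety of the map $(f,\ldots,f)$ on $(\P^k)^m$ is defined by equations of the forms
\[
 x_i=p\quad(p\text{ a periodic point}),\qquad x_i=f^n(x_j)\quad(n\geq0,\ i\neq j).
\]
In particular, if its coordinate projections are dominant, its period is one.
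\end{theorem}

The proof of Theorem~\ref{thm:main} starts from the fact that $f$ is not birational on a positive proportion of the members of a periodic cycle. Such members lift to the varieties $f^n(x)=f^n(x')$, which play the role of the curves $A^n(x)=A^n(y)$ in Pakovich's work \cite{PakTame}. We prove that, for minimal $f$, the relevant components are of general type. The method of Green--Griffiths \cite{GG} and Demailly \cite{Dem} then produces an algebraic differential equation satisfied by these members. A recurrence argument of the kind found in \cite{BGT,Gig} turns it into an invariant equation, and we show that a minimal map has none. Only finitely many algebraic data enter the argument, so it applies to a limit of maps. It does not give an explicit value of $N_0$.

Section~2 collects elementary facts and the results we quote. Section~3 excludes invariant differential equations, and Section~4 treats the varieties $f^n(x)=f^n(x')$. Theorems~\ref{thm:main} and~\ref{thm:growth} are proved in Section~5, and Corollary~\ref{cor:DM} and Theorem~\ref{thm:product} in Section~6.

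\section{Preliminaries}

We write $X=\P^k$ and $L=\mathcal O(1)$, and denote by $\Crit(f)$ the critical locus of $f$. Subvarieties and hypersurfaces are irreducible. A \emph{cover} of $X$ is a finite surjective morphism to $X$ from a normal variety, and pull-backs of covers are always normalized. A variety is of general type if a resolution of it is. We use without further mention that periodic points are Zariski dense \cite{F03}, and that iterates of a minimal map are minimal.

\subsection{Minimal maps and semiconjugacies}

\begin{lemma}\label{lem:basic}
Let $f$ be minimal.
\begin{enumerate}
\item A proper closed subset $S\subset X$ with $f(S)\subset S$ is finite. The members of a forward or backward orbit of hypersurfaces are pairwise distinct.
\item A subvariety of $X^m$ that is periodic under $(f,\ldots,f)$ and dominates $m-1$ of the factors has dimension $(m-1)k$ or $mk$.
\item A cover of $X$, possibly disconnected, that is isomorphic to a union of components of its pull-back by $f$ is trivial.
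\end{enumerate}
\end{lemma}

\begin{proof}
Since $f$ is finite, it maps the finite set of top-dimensional components of $S$ to itself, so one of them is periodic. A repetition in an orbit also gives a periodic hypersurface. This proves (1). For (2), apply (1) to the fiber over a general periodic point of $X^{m-1}$. In (3), the branch divisor $B$ satisfies $B\subset f^{-1}(B)$, so it is empty by (1). The cover is then trivial by purity of the branch locus and simple connectedness of $X$.
\end{proof}

The next lemma is an analogue of \cite[Proposition~3.3]{PakInv}.

\begin{lemma}\label{lem:semi}
Let $f$ be minimal and let $V$ be a variety of dimension $k$. Let $h\colon V\dashrightarrow V$ and $\pi\colon V\dashrightarrow X$ be dominant maps with $\pi\circ h=f\circ\pi$. Then $h^n=u\circ\pi$ for some $n\geq1$ and some rational map $u\colon X\dashrightarrow V$.
\end{lemma}

\begin{proof}
Put $K=\pi^*\C(X)$ and $M_n=K\cdot h^{n*}\C(V)$. These finite extensions of $K$ decrease, and $M_{n+1}=K\cdot h^*M_n$. For large $n$ we have $M_{n+1}=M_n$, so the cover of $X$ defined by $M_n$ is a component of its pull-back by $f$. Hence $M_n=K$ by Lemma~\ref{lem:basic}(3).
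\end{proof}

\subsection{Jets}

For $0<r<k$ and $N\geq1$, let $J=J^r_N\to X$ be the bundle of $N$-jets of smooth $r$-dimensional germs. It is an irreducible variety. The jets of an $r$-dimensional subvariety $Z$ at its smooth points form an irreducible subset $Z^{(N)}\subset J$. Over $X\setminus\Crit(f)$, the map $f$ lifts to $J$ and is an isomorphism on fibers. For a subvariety $V\subset J$ dominating $X$, we write $f(V)$ for the closure of its image. It has the same dimension as $V$.

For a smooth variety $Y$, let $E_m(Y)$ be the Green--Griffiths bundle of jet differentials of weight $m$. Its sections are functions on jets of parametrized curves $\gamma$ that are weighted homogeneous polynomials of degree $m$ in $\gamma',\ldots,\gamma^{(m)}$. They can be pulled back by morphisms. The bundle $E_m(Y)$ has a filtration whose quotients are direct summands of bundles $\Omega_Y^{\otimes a}$ with $1\leq a\leq m$ (see \cite{GG}).

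\subsection{Results used in the proofs}

\begin{theorem}[Fakhruddin {\cite[Theorem~1.3]{F14}}]\label{thm:F}
If $f\in\End$ lies on no proper closed subset defined over $\Q$, then $f$ has no intermediate periodic subvariety.
\end{theorem}

\begin{theorem}[Dinh--Sibony {\cite[Theorem~1.1]{DS}}]\label{thm:DS}
If $f$ has no nonempty proper totally invariant algebraic subset, then for every effective divisor $B$ the currents $d^{-n}f^{n*}[B]$ converge to $\deg B$ times the Green current.
\end{theorem}

This applies to minimal maps. The Green current has continuous potentials and Lelong numbers are upper semicontinuous, so
\begin{equation}\label{eq:mult}
 \max_{x\in X}\operatorname{mult}_x f^{n*}B=o(d^n).
\end{equation}

\begin{theorem}[Demailly \cite{Dem}]\label{thm:Dem}
If $Y$ is a smooth projective variety of general type and $A$ is a line bundle on $Y$, then $H^0(Y,E_m(Y)\otimes A^{-1})\neq0$ for some $m\geq1$.
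\end{theorem}

The theorem is usually stated for ample $A$. The general case follows by taking a power of a section and multiplying by a section of a line bundle.

\begin{theorem}[Miyaoka--Mori \cite{MM}, {\cite[Theorem~II.5.8]{Kol}}]\label{thm:MM}
Let $Z$ be a normal projective variety of dimension $r$, and let $H$ be an ample Cartier divisor with $-K_Z\cdot H^{r-1}\geq\varepsilon H^r$, where $\varepsilon>0$. Then a general point of $Z$ lies on a rational curve of $H$-degree at most $2r/\varepsilon$.
\end{theorem}

The last result is needed only for Theorem~\ref{thm:product}.

\begin{theorem}[Zhang {\cite[Theorem~A]{Zhang}}]\label{thm:Zh}
For $f$ in a nonempty Zariski open subset of $\End$, every nonconstant endomorphism of $\P^k$ commuting with an iterate of $f$ equals $f^n$ for some $n\geq0$.
\end{theorem}

\section{Invariant differential equations}

The argument of this section follows Cartan's analysis of transitive pseudogroups. In Malgrange's language it says that the Galois envelope of a minimal map is large. The case of $\P^1$ was studied by Casale \cite{Cas}.

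\begin{proposition}\label{prop:jets}
Let $f$ be minimal. Then no proper subvariety $V\subset J^r_N$ dominating $X$ is periodic under $f$.
\end{proposition}

\begin{proof}
Suppose that $V$ is such a subvariety. We may assume that $f(V)=V$ and, taking a preimage of $V$ if necessary, that $N\geq2$. Let $G$ be the group of $N$-jets of automorphisms of $(\C^k,0)$, let $\mathcal F\to X$ be the principal $G$-bundle of $N$-frames, and let $J_0$ be the standard fiber of $J$. It is a homogeneous space of $G$.

\emph{Step 1: an invariant reduction.} Embed $J_0$ equivariantly in a projective space. Sending a frame $\varphi$ at $x$ to the closure of $\varphi^{-1}(V_x)\subset J_0$ defines a $G$-equivariant rational map $\Phi$ from $\mathcal F$ to a Chow variety. For general $x$, the fibers $V_x$ and $V_{f(x)}$ are equidimensional with the same dimension and number of components, and $f$ embeds the first in the second. So $\Phi\circ f=\Phi$.

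There is no nonconstant rational function $u$ on $X$ with $u\circ f=u$, since its level sets would be invariant. By Rosenlicht's theorem, the closure of the image of $\Phi$ therefore has a dense orbit $G/\Gamma$. Here $\Gamma$ stabilizes a nonempty proper closed subset of $J_0$. Over a dense open set $U\subset X$, the map $\Phi$ thus defines a reduction $\cP$ of $\mathcal F$ to $\Gamma$, preserved by $f$.

The finite cover $\cP/\Gamma^0$ of $U$ is generically isomorphic to its pull-back by $f$, so it is trivial by Lemma~\ref{lem:basic}(3). Passing to an iterate of $f$ and a component of $\cP$, we may assume that $\Gamma$ is connected. We will reach a contradiction by proving that $\Gamma$ is transitive on $J_0$. Let $\Gamma_1\subset\GL_k$ be the group of its linear parts.

Recall that at a general point of a hypersurface $Q$, any iterate of $f$ has the form
\begin{equation}\label{eq:fold}
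 (z_1,z_2,\ldots,z_k)\longmapsto(z_1^e,z_2,\ldots,z_k),\qquad Q=\{z_1=0\},
\end{equation}
in suitable local coordinates on the source and target.

\emph{Step 2: $\Gamma_1$ is irreducible.} Otherwise $f$ preserves a distribution $0\neq\cD\subsetneq TX$, which is a subbundle outside codimension two. Since $TX$ is ample, $\det(TX/\cD)$ has positive degree. The map $\det(TX/\cD)\to f^*\det(TX/\cD)$ induced by $df$ therefore vanishes along some hypersurface $R$. By \eqref{eq:fold}, this forces $\cD$ to be tangent to $f(R)$. Again by \eqref{eq:fold}, a local frame of $\cD$ tangent to a hypersurface lifts to a frame tangent to each of its preimages. So $\cD$ is tangent to infinitely many hypersurfaces $\{q_i=0\}$ in an affine chart.

We now use the argument of Darboux and Jouanolou \cite{Jou}. Choose finitely many polynomial vector fields $\xi$ in $\cD$ that span it generically. The functions $\xi(q_i)/q_i$ are polynomials of bounded degree. Hence the closed forms $\sum\lambda_i\,dq_i/q_i$ annihilating $\cD$ make up an infinite-dimensional complex vector space. Let $\omega_1,\ldots,\omega_s$ be a maximal subset of it that is independent over $\C(X)$. Some other member equals $\sum v_i\omega_i$ with the $v_i\in\C(X)$ not all constant. Differentiating gives $\sum dv_i\wedge\omega_i=0$, so each $dv_i$ lies in the span of the $\omega_i$ and annihilates $\cD$.

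Thus the field of rational first integrals of $\cD$ has transcendence degree $t$ with $0<t<k$. It is stable under $f^*$. Let $u=(u_1,\ldots,u_t)$ be a transcendence basis, and let $p$ be a point, fixed by some $f^n$, at which $u$ is a regular submersion. The functions $u_i\circ f^n$ are regular at $p$ and algebraic over $\C(u)$, so they are constant along the fiber of $u$ near $p$. The closure of the component of this fiber through $p$ is then invariant under $f^n$. This contradicts minimality.

\emph{Step 3: $\Gamma_1=\GL_k$.} Going far enough backward and forward from a critical hypersurface, and using Lemma~\ref{lem:basic}(1), we find a hypersurface $Q$ and an iterate $f^n$ ramified along $Q$, such that both $Q$ and $f^n(Q)$ meet $U$. Write $f^n$ in the form \eqref{eq:fold}, with $e\geq2$ and both origins in $U$.

Express $df^n$ along the $z_1$-axis in local sections of $\cP$. We obtain an element of $\Gamma_1(\C((z_1)))$ with elementary divisors $z_1^{e-1},1,\ldots,1$. The group $\Gamma_1$ is reductive, being irreducible. By the Cartan--Iwahori decomposition it has a cocharacter with weights $e-1,0,\ldots,0$. So its Lie algebra $\mathfrak g$ contains a projector of rank one, say onto $\C v$ along $W$.

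The projector defines a grading $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$, with $\mathfrak g_{-1}\subset\operatorname{Hom}(\C v,W)$ and $\mathfrak g_1\subset\operatorname{Hom}(W,\C v)$. The subspace $\C v+\mathfrak g_{-1}v$ is $\mathfrak g$-invariant, so the first inclusion is an equality. By duality so is the second. These two spaces generate $\mathfrak{sl}_k$, and hence $\mathfrak g=\mathfrak{gl}_k$.

\emph{Step 4: transitivity.} Levi subgroups of $G$ are conjugate, so we may assume that $\Gamma$ contains the linear group $\GL_k$. Its Lie algebra is then a graded algebra of truncated vector fields. As a $\GL_k$-module, the space of quadratic vector fields is the sum of two non-isomorphic irreducible pieces: the divergence-free fields, and the multiples of the Euler field by linear forms.

Suppose that the first piece is not contained in the Lie algebra. Then $\Gamma$ preserves the set of $2$-jets of lines through $0$. So $\cP$ defines an $f$-invariant projective connection on $U$, that is, a second-order equation with exactly one solution curve through each point in each direction. In the coordinates of Step~3, take the solutions through the origin in the directions $c\,\partial_1+\partial_2$, for $c=1,2$. Their images under \eqref{eq:fold} have the form
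\[
 t\longmapsto\bigl(c^et^e+O(t^{e+1}),\,t,\,O(t^2),\ldots,O(t^2)\bigr).
\]
These are two distinct solutions through the origin with the same direction, which is impossible.

Hence the Lie algebra contains $z_1^2\partial_k$ and $z_1^2\partial_1-2z_1z_k\partial_k$. Since
\[
 [z_1^2\partial_1-2z_1z_k\partial_k,\;z_1^n\partial_k]=(n+2)z_1^{n+1}\partial_k,
\]
it contains all $z_1^n\partial_k$. By $\GL_k$-invariance it contains $\phi(z_1,\ldots,z_r)\partial_j$ for all $j>r$ and all $\phi$ vanishing at $0$. The corresponding shears, together with $\GL_k$, act transitively on $J_0$.
\end{proof}

\section{Fiber products of iterates}

For $n\geq1$, let $\cY_n$ be the finite set of components of
\[
 \{(x,x')\in X\times X: f^n(x)=f^n(x')\}
\]
on which $f^{n-1}(x)\not\equiv f^{n-1}(x')$. Each of them has dimension $k$ and is finite over both factors. The map $(f,f)$ sends members of $\cY_{n+1}$ onto members of $\cY_n$. We will prove the following.

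\begin{proposition}\label{prop:gt}
If $f$ is minimal, there is an $n_0$ such that all members of $\cY_{n_0}$ are of general type.
\end{proposition}

We first consider pull-backs of a single cover.

\begin{lemma}\label{lem:cover}
Let $f$ be minimal, and let $\pi_n\colon Y_n\to X$, $n\geq0$, be irreducible covers such that $Y_{n+1}$ is a component of the pull-back of $Y_n$ by $f$. If no $Y_n$ is of general type, then $\deg\pi_n=1$ for large $n$.
\end{lemma}

\begin{proof}
Let $B$ be the reduced branch divisor of $\pi_0$. Then $\pi_n$ is branched only over $f^{-n}(B)$. The forward orbit of a critical hypersurface contains each component of $B$ at most once, so for large $n$ no component of $f^{-n}(B)$ is postcritical. After shifting indices, it suffices to derive a contradiction from the assumptions that $\deg\pi_0\geq2$ and that all iterates of $f$ are \'etale over the generic points of $B$.

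Let $\hat\pi_n\colon\hat Y_n\to X$ be obtained by resolving $Y_n$, and put $L_n=\hat\pi_n^*L$. The ramification divisor $R_n$ of $\hat\pi_n$ is effective and linearly equivalent to $K_{\hat Y_n}+(k+1)L_n$.

The preimage $C\subset\hat Y_0$ of a general line is a smooth irreducible curve, and $h^0(C,K_C+L_0)=g(C)-1+\deg\pi_0>0$. By adjunction and Kawamata--Viehweg vanishing, applied to the successive hyperplane sections, these sections lift to sections of $K_{\hat Y_0}+kL_0$. Divide a nonzero such section by the section defining $R_0$. We get a rational section $\theta$ of $\pi_0^*L^{-1}$ on $Y_0$ whose polar divisor is bounded by the ramification divisor of $\pi_0$, hence by $\pi_0^*B$.

Let $\Pi$ be the polar divisor of the pull-back of $\theta$ to $\hat Y_n$. Then $\Pi-d^nL_n$ is linearly equivalent to an effective divisor, and $\Pi\leq\hat\pi_n^*f^{n*}B$. Every component $D$ of $\Pi$ occurs in $R_n$. This is clear if $D$ is contracted by $\hat\pi_n$. Otherwise $D$ lies over a ramification divisor of $\pi_0$, along which the base change by $f^n$ is \'etale.

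Let $\mu_n$ be the maximal multiplicity of $f^{n*}B$, and let $q$ be a local equation of this divisor. The function $|q|^{-2c}$ is locally integrable for $c<1/\mu_n$. A change of variables at a general point of $D$ therefore gives
\[
 \ord_D\Pi\leq\ord_D(q\circ\hat\pi_n)\leq\mu_n(1+\ord_DR_n)\leq2\mu_n\ord_DR_n.
\]
Thus $2\mu_n\bigl(K_{\hat Y_n}+(k+1)L_n\bigr)-d^nL_n$ is linearly equivalent to an effective divisor. By \eqref{eq:mult}, $K_{\hat Y_n}$ is big for large $n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gt}]
A generically finite cover of a variety of general type is of general type. So if the proposition fails, K\"onig's lemma gives a chain $Y_j\in\cY_j$ with $(f,f)(Y_{j+1})=Y_j$, none of whose members is of general type. The $Y_j$ are pairwise distinct.

Let $F$ be the union of the fields $\C(Y_j)$, and let $(x_j,x_j')\in X(F)^2$ be the generic point of $Y_j$. Put $x_j=x'_j=f^{1-j}(x_1)$ for $j\leq0$. Then $f(x_{j+1})=x_j$ and $f(x'_{j+1})=x'_j$ for all $j$. Lemma~\ref{lem:cover}, applied to the extensions $\C(x_n,x_j')/\C(x_n)$ for $n\geq j$, shows that $x_j'$ is defined over some $\C(x_n)$. By symmetry,
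\begin{equation}\label{eq:F}
 F=\bigcup_n\C(x_n)=\bigcup_n\C(x_n').
\end{equation}
We will deduce that all the $Y_j$ lie on one hypersurface.

\emph{Step 1: common zeros.} Fix a critical hypersurface $R$. Choose $Q=f^a(R)$ so that $Q$ is in the strict forward orbit of every critical hypersurface whose forward orbit meets that of $R$. By Lemma~\ref{lem:basic}(1), if $R'$ is critical and $t\geq0$, then
\begin{equation}\label{eq:orbit}
 f^s(R')=f^t(Q)\quad\Longrightarrow\quad s>t\ \text{ and }\ f^{s-t}(R')=Q.
\end{equation}
Let $\alpha$ and $\beta$ be reduced equations of $R$ and $f^{-a}(Q)$, and let $c$ bound their degrees. Put $\alpha_i=\alpha\circ f^i$ and $\beta_i=\beta\circ f^i$. Let $e_0$ be the product of the ramification indices of $f$ along all critical hypersurfaces.

Let $D$ be a prime divisor on the normalization of $Y_j$ along which $\alpha_i(x_j)$ vanishes. We claim that
\begin{equation}\label{eq:share}
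 \ord_D\alpha_i(x_j)\leq e_0\qquad\text{and}\qquad\ord_D\beta_i(x_j')\geq1.
\end{equation}
Extend $\ord_D$ to a valuation $v$ of $F$. Its centers $Q_n$ on the models $x_n$, and $Q_n'$ on the models $x_n'$, form two backward orbits of hypersurfaces, and $Q_{j-i}=R$. By \eqref{eq:F}, the ramification index of $v$ over $\C(x_{j-i})$ is the product of the indices of $f$ along the $Q_n$ with $n>j-i$. These hypersurfaces are distinct, which gives the first inequality.

For the second we must show that $Q'_t=Q$, where $t=j-i-a$. If $t\leq0$, then $Q'_t=Q_t=Q$. If $t>0$, then $v$ is ramified over $\C(x_0)$, because $Q_{j-i}$ is critical. By \eqref{eq:F}, some $Q'_s$ with $s\geq1$ is critical. Since $f^s(Q'_s)=Q_0=f^t(Q)$, the implication \eqref{eq:orbit} gives $Q'_t=Q$.

\emph{Step 2: an auxiliary polynomial.} We argue as in the known bounds for greatest common divisors over function fields (compare \cite{CZ}). Fix $n>(4cke_0)^2$ and put $\eta=1/(2ck\sqrt n)$. For a large integer $A$, set $w_i=\lceil\eta A/d^i\rceil$ and $h=\binom{A+k-1}{k-1}$.

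Modulo a form of degree $\delta$, the forms of any given degree at most $A$ make up a space of dimension at most $\delta h$. Consequently, for a form $\Psi(x,x')$ of bidegree $(A,A)$, membership in the ideal $(\alpha_i(x),\beta_i(x'))^{w_i}$ imposes at most
\[
 w_i^2(cd^ih)^2\leq4\eta^2c^2A^2h^2
\]
linear conditions. For $0\leq i<n$ together this gives at most $A^2h^2/k^2<\binom{A+k}{k}^2$ conditions. So some $\Psi\neq0$ lies in all $n$ ideals.

On the normalization of $Y_j$, the class $H=x_j^*L$ is ample and numerically equal to $x_j'^*L$. Let $D_i$ be the reduced zero divisor of $\alpha_i(x_j)$. The $D_i$ have no common components, since $R$ is not periodic. By \eqref{eq:share}, we have $D_i\cdot H^{k-1}\geq d^iH^k/e_0$, and $\Psi$ vanishes to order at least $w_i$ along $D_i$. If $\Psi$ did not vanish identically on $Y_j$, we would get
\[
 2A\geq\sum_{i<n}\frac{w_id^i}{e_0}\geq\frac{n\eta A}{e_0}>2A.
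\]
Hence $\Psi$ vanishes on every $Y_j$.

\emph{Step 3.} The Zariski closure $W$ of $\bigcup Y_j$ thus satisfies $k<\dim W<2k$. Since $(f,f)(W)\supset W$, its top-dimensional components are permuted by $(f,f)$. Each of them contains some $Y_j$, so it dominates the first factor. This contradicts Lemma~\ref{lem:basic}(2).
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:growth}}

\subsection{A differential equation}

By \emph{jet data} for a map $f\in\End$ we mean integers $n_0,m\geq1$ together with, for each $Y\in\cY_{n_0}$, a projective resolution $\hat Y$ and a nonzero section
\[
 P_Y\in H^0\bigl(\hat Y,E_m(\hat Y)\otimes x^*L^{-1}\bigr).
\]
Here $x\colon\hat Y\to X$ is the first projection. A minimal map has jet data, by Proposition~\ref{prop:gt} and Theorem~\ref{thm:Dem}. A common weight $m$ is obtained by taking powers and multiplying by sections of $x^*L$.

Fix jet data and an integer $r$ with $0<r<k$, and put
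\[
 \varepsilon=\frac1{2m\,d^{(k+1)n_0}}.
\]
For $N\geq m$ we define three closed subsets of $J=J^r_N$.

Choose a dense open set $X^\circ\subset X$ over which $f^{n_0}$ and all the maps $f^{n_0}\circ x\colon\hat Y\to X$ are finite \'etale, and over which the resolutions are isomorphisms. Let $\cW_0$ be the part of $J$ lying over $X\setminus X^\circ$.

Let $\cW_1$ be the closure of the set of jets over $X^\circ$ having a lift to some $\hat Y$ such that $P_Y$ vanishes on all curve jets contained in the lift. This is a proper subset. Indeed, the $P_Y$ vanish on no lift of a general curve jet, and such a jet is contained in some $r$-dimensional one.

Let $\cW_2$ be the closure of the set of jets that contain the $N$-jet, at a smooth point, of a curve of degree at most $2r/\varepsilon$. These curve jets form a family whose dimension is bounded independently of $N$, and containing a given one imposes $N(k-r)$ conditions. We fix $N$, depending only on $k,d,n_0,m$, so that $\cW_2\neq J$. Then
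\[
 \cW=\cW_0\cup\cW_1\cup\cW_2
\]
is a proper closed subset of $J$.

\begin{proposition}\label{prop:ode}
Let $f$ be a map with jet data, let $Z\subset X$ be a subvariety of dimension $r$, and put $Z_j=f^j(Z)$. There is a $j_0$, depending only on $Z,k,d,n_0,m$, with the following property. If $j\geq j_0$ and $f\colon Z_{j-1}\to Z_j$ is not birational, then $Z_j^{(N)}\subset\cW$.
\end{proposition}

\begin{proof}
We may assume that $Z_j$ meets $X^\circ$. Let $\bar Z_j$ be its normalization, and put
\[
 \sigma_j=-\frac{K_{\bar Z_j}\cdot L^{r-1}}{\deg Z_j}.
\]
If $\sigma_j\geq\varepsilon$, then by Theorem~\ref{thm:MM} the curves of degree at most $2r/\varepsilon$ in $Z_j$ have dense union, and $Z_j^{(N)}\subset\cW_2$. So assume that $\sigma_j<\varepsilon$.

For $i<j$, let $\delta$ be the degree of $h=f^{j-i}\colon\bar Z_i\to\bar Z_j$, and let $R_h=K_{\bar Z_i}-h^*K_{\bar Z_j}$ be its ramification divisor. Since $h^*L=d^{j-i}L$, the projection formula gives
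\[
 0\leq\frac{h_*R_h\cdot L^{r-1}}{\deg Z_j}=\delta\,(\sigma_j-d^{i-j}\sigma_i).
\]
In particular $\sigma_i\geq d^{-i}\sigma_0$ for all $i$. Now take $i=j-n_0$, so that $\delta\leq d^{kn_0}$. The reduced branch divisor $B$ of $\bar Z_{j-n_0}\to\bar Z_j$ then satisfies
\begin{equation}\label{eq:branch}
 \frac{B\cdot L^{r-1}}{\deg Z_j}\leq d^{kn_0}(\varepsilon-d^{-j}\sigma_0).
\end{equation}

Consider the fiber product $\bar Z_0\times_{\bar Z_j}\bar Z_{j-n_0}$. Denote its projections by $p$ and $x'$, and put $x=f^{j-n_0}\circ p$ and $y=f^j\circ p$. Since $Z_{j-1}\to Z_j$ is not birational, there is a component dominating $\bar Z_0$ on which $f^{n_0-1}\circ x\neq f^{n_0-1}\circ x'$. Let $T$ be its normalization. The pair $(x,x')$ maps $T$ into some $Y\in\cY_{n_0}$. It lifts to a morphism $T^\circ\to\hat Y$, where $T^\circ\subset T$ is a smooth open set whose complement has codimension at least two. We claim that the pull-back of $P_Y$ to $T^\circ$ vanishes if $j$ is large. This implies $Z_j^{(N)}\subset\cW_1$ and finishes the proof.

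Choose an integer $c\geq0$ and $r$ generically independent sections of the tangent sheaf of $\bar Z_0$ twisted by $L^c$. The ramification divisor of $p$ is at most $y^*B$. So these sections lift to vector fields on $T^\circ$ with values in $p^*L^c\otimes\mathcal O(y^*B)$.

If the pull-back of $P_Y$ is nonzero, the filtration of $E_m$ gives a nonzero section of $\Omega_{T^\circ}^{\otimes a}\otimes x^*L^{-1}$ with $1\leq a\leq m$. Contracting it with suitable lifted fields, we find that
\[
 a\,(c\,p^*L+y^*B)-x^*L
\]
is linearly equivalent to an effective divisor on $T$. Intersect with $(y^*L)^{r-1}$, and use $p^*L\equiv d^{-j}y^*L$, $x^*L\equiv d^{-n_0}y^*L$ and \eqref{eq:branch}. This gives
\[
 d^{-n_0}\leq m\bigl(cd^{-j}+d^{kn_0}(\varepsilon-d^{-j}\sigma_0)\bigr).
\]
As $j\to\infty$, the right side tends to $d^{-n_0}/2$. So the inequality fails for large $j$, and the claim follows.
\end{proof}

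\subsection{Passage to a limit}

Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers. Limits, and the words ``almost all'', will refer to it. The ultrapower $\mathbf k$ of $\C$ is algebraically closed, of characteristic zero and of the cardinality of the continuum. It is therefore isomorphic to $\C$, and all preceding results hold over it.

A sequence $f_s\in\End$ defines an endomorphism $f$ of $X_{\mathbf k}$, its \emph{ultraproduct}. Conversely, a quasi-projective variety, a morphism or a section of a vector bundle over $\mathbf k$ is represented by a sequence of such objects over $\C$, given by equations of bounded degree. Dimension, irreducibility, smoothness, inclusions and images are the same for the object as for almost all members of the sequence (see \cite{vdDS}).

\begin{proposition}\label{prop:limit}
Let $f_s\in\End$ be a sequence whose ultraproduct $f$ is minimal, and let $Z_s\subset X$ be subvarieties of dimension $r$, with $0<r<k$. There are integers $j_s$, constant if the $Z_s$ are, with the following property. For any finite intervals of integers $I_s\subset[j_s,\infty)$ with $|I_s|\to\infty$, the proportion of $j\in I_s$ such that $f_s$ is not birational on $f_s^{j-1}(Z_s)$ has limit zero.
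\end{proposition}

\begin{proof}
Choose jet data for $f$, and let $\cW$ be the corresponding proper closed subset of $J_{\mathbf k}$. They are represented by jet data for almost all $f_s$, with the same $n_0,m,N$, and by the corresponding sets $\cW_s$. Let $j_s$ be given by Proposition~\ref{prop:ode}. For a closed subset $V\subset J_{\mathbf k}$ represented by $(V_s)$, put
\[
 \rho(V)=\lim_{\mathcal U}\frac{\#\{j\in I_s:\ f_s^j(Z_s)^{(N)}\subset V_s\}}{|I_s|}.
\]
By Proposition~\ref{prop:ode}, it suffices to prove that $\rho(\cW)=0$. Define $\rho$ on closed subsets of $X_{\mathbf k}$ in the same way, using $f_s^j(Z_s)$ itself. In both cases irreducibility gives
\[
 \rho(V\cup V')+\rho(V\cap V')=\rho(V)+\rho(V').
\]

Suppose that $\rho(V)>0$ for a proper closed $V\subset X_{\mathbf k}$. Choose such a $V$ irreducible and of least dimension; then $\dim V\geq r$. Since $|I_s|\to\infty$, we have $\rho(f^i(V))\geq\rho(V)$ for all $i$. By the choice of $V$, the function $\rho$ vanishes on the intersection of two distinct subvarieties $f^i(V)$. As $\rho\leq1$, there are only finitely many of them. So one of them is an intermediate periodic subvariety, a contradiction.

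It follows that $\rho$ vanishes on closed subsets of $J_{\mathbf k}$ that do not dominate $X_{\mathbf k}$. It also follows that the indices $j$ with $f_s^j(Z_s)\subset\Crit(f_s)$ are negligible. Hence $\rho(f(V))\geq\rho(V)$ for subvarieties $V\subset J_{\mathbf k}$ dominating $X_{\mathbf k}$. If $\rho(\cW)>0$, the argument of the previous paragraph produces a proper periodic subvariety of $J_{\mathbf k}$ dominating $X_{\mathbf k}$. This contradicts Proposition~\ref{prop:jets}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cB_n\subset\End$ consist of the maps $f$ for which there is a nonzero effective cycle $\xi$, of pure dimension $r$ and degree at most $n$, such that either
\begin{enumerate}
\item[(a)] $0<r<k$ and $f^p_*\xi=d^{pr}\xi$ for some $1\leq p\leq n$, or
\item[(b)] $r=0$ and $f^*\xi=d^k\xi$.
\end{enumerate}
These are closed conditions on $(f,\xi)$, and Chow varieties are projective. So $\cB_n$ is Zariski closed, and it is defined over $\Q$. In case (a), the components of $\xi$ have degree at most $n$ and period at most $n^2$. In case (b), the support of $\xi$ is totally invariant. The non-minimal maps are exactly the members of the increasing union $\bigcup\cB_n$. We show that this union equals a single $\cB_n$, and then we can take $N_0=n^2$.

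Otherwise there are non-minimal maps $f_s\notin\cB_s$. Their ultraproduct $f$ lies in no $\cB_n(\mathbf k)$, so it is minimal.

Suppose that almost all $f_s$ have an intermediate periodic subvariety $Z_s$. We may assume that its dimension $r$ is constant. If $p$ is its period, the degrees of $f_s$ on the $p$ members of the cycle have product $d^{pr}$, and each is at most $d^k$. So $f_s$ is not birational on at least a proportion $r/k$ of them. Taking for $I_s$ an interval made of $s$ full periods beyond $j_s$, we contradict Proposition~\ref{prop:limit}.

Hence almost all $f_s$ have a finite totally invariant set $S_s$, and $|S_s|>s$. All points of $S_s$ are critical. The decreasing sets $\bigcap_{i\leq t}f^{-i}(\Crit(f))$ stabilize to a proper closed set that $f$ maps into itself. By Lemma~\ref{lem:basic}(1), they are finite for some $t$. For this $t$, the corresponding sets for almost all $f_s$ have bounded cardinality. They contain $S_s$, which is again a contradiction.

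It remains to exhibit a minimal map. Take $f$ lying on no proper closed subset defined over $\Q$. It has no intermediate periodic subvariety by Theorem~\ref{thm:F}. For each $n$, condition (b) defines a closed subset over $\Q$, which is proper by Example~\ref{ex:sym} below. So $f$ is minimal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
The ultraproduct of the constant sequence $f$ is minimal, since it lies in no $\cB_n(\mathbf k)$. Suppose that the indices $j$ for which $f$ is not birational on $f^j(Z)$ have positive upper density. Then there are intervals, with lengths and left endpoints tending to infinity, in which their proportion is bounded away from zero. This contradicts Proposition~\ref{prop:limit}. It follows that $\deg(f^n|_Z)=d^{\,o(n)}$, and the formula
\[
 \deg f^n(Z)=d^{\,n\dim Z}\deg Z/\deg(f^n|_Z)
\]
gives the stated limit.
\end{proof}

\begin{example}\label{ex:sym}
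A rational function $g$ of degree $d$ acts on effective divisors of degree $k$ on $\P^1$, and so defines a map $f\in\End$. If $g$ has no exceptional points, every point of $\P^k$ has an infinite backward orbit. Then $f$ has no nonempty finite totally invariant set.

The divisors containing a point $z$ form a hyperplane, which $f$ maps onto the hyperplane attached to $g(z)$. Thus $f$ has periodic hyperplanes of arbitrarily large period. This shows that the bound in Theorem~\ref{thm:main} cannot apply to all periodic subvarieties of a non-minimal map.
\end{example}

\section{Special subvarieties and periodic subvarieties of $(\P^k)^m$}

\begin{proof}[Proof of Corollary~\ref{cor:DM}]
Let $Z$ be $f$-special of dimension $r$, with $0<r<k$. By minimality, the subvariety $Y$ in the definition is $X$. Replace the maps by iterates and $Z$ by a forward image. We then have an endomorphism $g$ of $X$, of degree $d'\geq2$, with $g\circ f=f\circ g$ and $g(Z)=Z$.

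Lemma~\ref{lem:semi}, with $h=f$ and $\pi=g$, gives $f^n=u\circ g$ for some rational map $u$. The graph of $u$ is finite over $X$, so $u$ is a morphism. From $g\circ u\circ g=f^n\circ g$ we get $g\circ u=f^n=u\circ g$. Hence $f^{nj}=u^j\circ g^j$ for all $j$, and
\[
 \deg(f^{nj}|_Z)\geq\deg(g^j|_Z)=(d')^{jr}.
\]
This contradicts Theorem~\ref{thm:growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Let $f$ be minimal and satisfy Theorem~\ref{thm:Zh}. Let $V\subset X^m$ have period $p$. We use induction on $m$, the case $m=1$ being minimality.

If $V$ satisfies one of the listed equations, it is a graph over its projection forgetting $x_i$, and induction applies. So suppose that $V\neq X^m$ satisfies none of them. By induction, $V$ dominates any $m-1$ of the factors. By Lemma~\ref{lem:basic}(2), it has dimension $(m-1)k$.

Let $m=2$. The first projection of $V$ is finite. Indeed, the points with positive-dimensional fiber form a proper closed set that $f^p$ maps into itself. If it were nonempty, it would contain a periodic point. By Lemma~\ref{lem:basic}(1), the fiber over that point would be all of $X$, which is impossible since $V$ has dimension $k$ and dominates the first factor.

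By Lemma~\ref{lem:semi}, we have $f^{a}(x_2)=u(x_1)$ on $V$, for some $a$ and some rational map $u$. By finiteness, $u$ is a morphism, and by the invariance of $V$ it commutes with $f^p$. Hence $u=f^b$ by Theorem~\ref{thm:Zh}. Applying a large iterate of $(f^p,f^p)$, we see that $V$ satisfies $x_2=f^{b-a}(x_1)$ or $x_1=f^{a-b}(x_2)$. This is a contradiction.

Let $m\geq3$, and consider the fiber $V_z\subset X\times X$ over a general periodic point $z\in X^{m-2}$. It has pure dimension $k$ and bounded degree. Its components dominate both factors, because the projections of $V$ forgetting $x_1$ or $x_2$ are generically finite. One of these components is periodic. By the case $m=2$, it is the graph of some $f^n$ or its transpose, and $n$ is bounded independently of $z$. So a single graph $G$ occurs for a Zariski dense set of $z$. Then $V=G\times X^{m-2}$, again a contradiction.

Finally, if the projections of $V$ are dominant, only equations of the second kind occur. These are preserved by $(f,\ldots,f)$, so $V$ has period one.
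\end{proof}

\end{document}
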